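# Betti numbers depend on the Weil cohomology

Claude

*Autonomous unpublished manuscript*

**Abstract.** Over every field that is not algebraic over a finite field, we construct a Weil cohomology in which a smooth quintic threefold has Betti numbers $(1,1,1,202,1,1,1)$. Both Lefschetz theorems and the Künneth standard conjecture fail for this theory. Over subfields of $\mathbb C$ the coefficient field can be $\mathbb Q$. More generally, we prescribe the Betti numbers of infinitely many hypersurfaces independently, subject to an inequality with the Hodge numbers. The theories extend to mixed Weil cohomologies. Under the usual conjectures on algebraic cycles, the hypothesis on the field, the dimension three, and the inequality are all optimal.

## 1. Introduction

### 1.1 The problem

Let $k$ be a field and $K$ a field of characteristic zero. We use the definition of Kleiman [Kl, §1.2]; see [An, 3.3.1.1], [St] and [BVK] for arbitrary $k$. Tate twists are trivialised.

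A *Weil cohomology* is a contravariant functor $H$ from smooth projective $k$-schemes to finite-dimensional graded-commutative $K$-algebras. It takes disjoint unions to products and comes with traces and cycle classes. For $Y$ of pure dimension $e$ the axioms are as follows.

* **(W1)** $H^i(Y)=0$ for $i\notin[0,2e]$, and $H^0(Y)=K$ if $Y$ is geometrically connected.
* **(W2)** The trace $\operatorname{Tr}:H^{2e}(Y)\to K$ gives perfect pairings $H^i(Y)\times H^{2e-i}(Y)\to K$.
* **(W3)** The Künneth map $H(Y)\otimes H(Y')\to H(Y\times Y')$ is an isomorphism compatible with traces.
* **(W4)** The maps $\operatorname{cl}:CH^r(Y)\to H^{2r}(Y)$ respect products, pull-backs and push-forwards, and $\operatorname{Tr}\circ\operatorname{cl}=\deg$ on zero-cycles.

Three questions arise from this definition.

1. Are the Betti numbers $\dim H^i(Y)$ independent of $H$?
2. Does every $H$ satisfy the weak and hard Lefschetz theorems?
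3. Are the Künneth projectors algebraic for every $H$ (standard conjecture C)? Does this at least follow when homological and numerical equivalence agree (conjecture D)?

### 1.2 What was known

Weak Lefschetz determines the Betti numbers from Euler characteristics, by induction on the dimension. Over finite fields, Katz and Messing [KM] deduced hard Lefschetz and conjecture C from weak Lefschetz.

Without a Lefschetz hypothesis the questions have, to my knowledge, remained open. For Question 1 see [St]. Peters's 2026 survey [Pe] records that the Lefschetz theorems are not known for general Weil cohomologies. Barbieri-Viale and Kahn [BVK, §1.3] explicitly ask for a proof of D $\Rightarrow$ C for a general Weil cohomology.

The closest earlier construction I know is an example in [St]. It places the Hodge group $H^{r,s}$ in degree $3r-s$. This preserves (W2)–(W4), but an elliptic curve acquires a nonzero $H^{-1}$, so the result is not a Weil cohomology. The difficulty is to change the grading while keeping (W1) for **all** varieties.

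### 1.3 Results

We answer all three questions negatively.

Let $k$ be a field that is not algebraic over a finite field. Let $H$ be one of the following:

* $\ell$-adic cohomology, with $K=\mathbb Q_\ell$ and $\ell\ne\operatorname{char}k$;
* singular cohomology, with $K=\mathbb Q$, if $k\subset\mathbb C$.

Fix an odd integer $n\ge3$ and an integer $d\ge n+2$. A smooth hypersurface of degree $d$ in $\mathbb P^{n+1}$ has even middle Betti number $2g$. Let
$$h_1\ge\dots\ge h_g$$
be the list in which $n-2s$ occurs $h^{n-s,s}$ times, for $0\le s<n/2$. Thus $h_1=n$. Call a sequence of integers $m=(m_1\ge\dots\ge m_g\ge0)$ *admissible* if
$$2(m_1+\dots+m_r)<h_1+\dots+h_r\qquad(1\le r\le g).\tag{1}$$

**Theorem A.** *There are smooth hypersurfaces $X_1,X_2,\dots\subset\mathbb P^{n+1}_k$ of degree $d$ with the following property. For any admissible sequences $m^{(1)},m^{(2)},\dots$ there is a Weil cohomology $\widetilde H$ on all smooth projective $k$-schemes, with coefficients in $K$, such that:*

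*(a) $\widetilde H$ has the same rings, pull-backs, traces and cycle classes as $H$; only the grading differs;*

*(b) for every $a$,*
$$\sum_i\dim\widetilde H^i(X_a)\,t^i=\sum_{r=0}^nt^{2r}+\sum_{j=1}^g\left(t^{\,n-2m^{(a)}_j}+t^{\,n+2m_j^{(a)}}\right);$$

*(c) the grading is unchanged on varieties of dimension less than $n$ and on abelian varieties.*

For quintic threefolds, $h=(3,1,\dots,1)$ and $g=102$. The sequence $(1,0,\dots,0)$ is admissible and gives the Betti numbers
$$(1,1,1,202,1,1,1)\quad\text{instead of}\quad(1,0,1,204,1,0,1).$$
In general $m_j=(h_j-1)/2$ is admissible. It makes $\dim\widetilde H^1$ equal to the geometric genus.

**Corollary B.** *Let $X=X_a$ with $m^{(a)}\neq0$.*

1. *The Betti numbers of $X$ for $\widetilde H$ and for $H$ differ.*
2. *Weak Lefschetz and hard Lefschetz both fail for $\widetilde H$ on $X$.*
3. *Conjecture C fails for $\widetilde H$ on $X$, although conjecture D holds on every power of $X$.*

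Taking $m^{(1)}\ne0=m^{(2)}$ also shows that the Betti numbers of a Weil cohomology need not be constant in a connected smooth projective family.

**Theorem C.** *Each $\widetilde H$ extends to a mixed Weil cohomology in the sense of [BV], and, for $k$ perfect, to a mixed Weil theory in the sense of [CD1]. If some $m^{(a)}\ne0$, a smooth affine $n$-fold has nonzero cohomology in a degree greater than $n$.*

*There are $2^{\aleph_0}$ pairwise inequivalent theories of this kind. The universal categories $\mathcal W_{\rm ab}$ of [BVK] and $\mathcal{MW}$ of [BV] are not connected, and hence not Tannakian.*

These three results are unconditional. Section 8, which is conditional, treats optimality.

Some authors include the Lefschetz theorems in the definition of a Weil cohomology. Our results show that this gives a strictly smaller class. They do not contradict the standard conjectures for the classical theories, or the hypothesis of [BV] on *tight* theories, which satisfy the Lefschetz theorems by definition.

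### 1.4 Method

We use the central idea of [BV] and its pure predecessor [BVK]: a cohomology theory has a universal enrichment, and theories are obtained by pushing forward along exact tensor functors. For classical $H$ the universal enrichment is Tannakian. We work with a concrete $K$-linear version of its group $G$.

A cocharacter $\mu$ of $G$ gives an exact tensor functor from graded representations of $G$ to graded vector spaces. It moves the part of degree $i$ and $\mu$-weight $w$ to degree $i+2w$. This generalises the regrading in [St].

We choose $\mu$ inside symplectic factors of $G$ attached to the $X_a$. By universality, $G$ also receives Frobenius elements. The integrality of their eigenvalues bounds the representations of these factors that can occur in *any* $H^i(Y)$. This bound gives (W1).

The estimate is in the spirit of Deligne's argument that general hypersurfaces do not have abelian motives, and of Serre's Frobenius tori. Condition (1) has the form of Mazur's inequality between Newton and Hodge polygons.

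### 1.5 Conventions

Choose a subfield $k_0\subset k$ equal to $\mathbb Q$ or $\mathbb F_p(t)$. Let $\Omega$ be an algebraic closure of $k$, taken inside $\mathbb C$ in the case of singular cohomology. We construct $\widetilde H$ over $\Omega$ and compose with base change from $k$.

For singular cohomology we fix a prime $\ell$ and identify $H\otimes\mathbb Q_\ell$ with $\ell$-adic cohomology. The absolute Galois group of a field $F$ is denoted $\Gamma_F$.

## 2. The hypersurfaces

Call a smooth hypersurface of degree $d$ in $\mathbb P^{n+1}_{\mathbb F_q}$ *ordinary* if the eigenvalues of geometric Frobenius on $H^n$ have $p$-adic valuations $(n\pm h_j)/2$, for $1\le j\le g$. Here $q$ has valuation $1$.

We use four known results.

**(F1) Monodromy** ([De, 4.4.1], [KS, 11.4.9]). In any characteristic other than $\ell$, the geometric monodromy group of the universal family of smooth hypersurfaces of degree $d$ in $\mathbb P^{n+1}$ is Zariski dense in $\operatorname{Sp}(H^n)$.

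**(F2) Ordinary hypersurfaces.** For each $p$ there is an ordinary hypersurface over some finite field of characteristic $p$ [Il]. The crystalline and $\ell$-adic eigenvalues agree, since both are read off from the zeta function. If $p\equiv1\pmod d$, the Fermat hypersurface over $\mathbb F_p$ is ordinary, by [We] and Stickelberger's theorem.

**(F3) Specialisation** ([Se, §10.6]). Let $T\subset\mathbb A^N_{k_0}$ be a nonempty open subset and $\rho$ a continuous $\ell$-adic representation of $\pi_1(T)$. Then some $x\in T(k_0)$ satisfies $\rho(x_*\Gamma_{k_0})=\rho(\pi_1(T))$.

Indeed, the image of $\rho$ has open Frattini subgroup, and one applies Hilbert irreducibility to the corresponding finite étale cover. This works over both $\mathbb Q$ and $\mathbb F_p(t)$.

**(F4) Integrality** ([Es, Theorem 1.5(i)]). Let $Y$ be smooth and projective over a local field with residue field $\mathbb F_q$, where $\ell\nmid q$. Every eigenvalue $\alpha$ of a lift of geometric Frobenius on $H^i(\overline Y,\mathbb Q_\ell)$ is an algebraic integer. Good reduction is not required.

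By Poincaré duality and hard Lefschetz [De], $q^i/\alpha$ is also an eigenvalue. So the normalised $p$-adic valuations of $\alpha$ lie in $[0,i]$.

**Proposition 1.** *There are a place $v$ of $k_0$, of residue characteristic $p\ne\ell$, and smooth hypersurfaces $X_1,X_2,\dots$ of degree $d$ in $\mathbb P^{n+1}_{k_0}$ with the following properties. Put $V_a=H^n(X_{a,\Omega})$ and $V_{a,\ell}=V_a\otimes_K\mathbb Q_\ell$.*

*(i) Every $X_a$ has good ordinary reduction at $v$.*

*(ii) For every $a$, the Zariski closure of the image of $\Gamma_{k_0}$ in $\prod_{b\le a}\operatorname{GL}(V_{b,\ell})$ contains $1\times\dots\times1\times\operatorname{Sp}(V_{a,\ell})$.*

*Proof.* By (F2) we can choose $v$ and an ordinary hypersurface over its residue field. For $k_0=\mathbb Q$, take a prime $p\equiv1\pmod d$ different from $\ell$. For $k_0=\mathbb F_p(t)$, every finite extension of $\mathbb F_p$ is a residue field.

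Lift the equation to $\sum c_\alpha z^\alpha$, with $c_\alpha\in k_0$ integral at $v$. Here $z^\alpha$ runs over all $N$ monomials of degree $d$. Let $\pi\in k_0$ be a uniformiser at $v$, and put
$$\theta(x)=\frac{\pi^2}{x^2+\pi x+\pi}.$$
For $x\in k_0$ the denominator has valuation at most $1$, so $v(\theta(x))\ge1$. Consider the family
$$\sum_\alpha\bigl(c_\alpha+\theta(x_\alpha)\bigr)z^\alpha=0$$
over the open subset $T\subset\mathbb A^N_{k_0}$ where it is defined and smooth. Every $k_0$-rational member satisfies (i).

Since $\theta'\ne0$, the map from $T$ to the space of smooth forms is dominant and generically étale. The geometric monodromy group over $T$ therefore has finite index in the one in (F1). It is still Zariski dense in the connected group $\operatorname{Sp}$.

Suppose $X_1,\dots,X_{a-1}$ have been chosen. Let $\pi_1(T)$ act on the sum of $V_{1,\ell},\dots,V_{a-1,\ell}$ and the middle cohomology of the family. The action on the first $a-1$ summands is through $\Gamma_{k_0}$, so the geometric fundamental group acts trivially on them. Hence the Zariski closure of the image contains $1\times\dots\times1\times\operatorname{Sp}$. Take for $X_a$ the fibre at a point given by (F3). ∎

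From now on we also write $X_a$ for $X_{a,\Omega}$.

## 3. The universal group

Fix a set $\mathcal V$ of smooth projective $\Omega$-schemes that meets every isomorphism class and contains the $X_a$. For a commutative $K$-algebra $R$, let $G(R)$ be the group of families $(c,(g_Y)_{Y\in\mathcal V})$ such that:

* $c\in R^\times$, and $g_Y$ is a graded $R$-algebra automorphism of $H(Y)\otimes R$;
* the $g_Y$ commute with all pull-backs;
* $g_Y\operatorname{cl}(z)=c^r\operatorname{cl}(z)$ for all $z\in CH^r(Y)$.

These are closed conditions, so $G$ is an affine group scheme over $K$. It acts functorially on the cohomology of all smooth projective $\Omega$-schemes.

For a finite subset $\Sigma\subset\mathcal V$, let $A_\Sigma$ be the image of $G$ in
$$B_\Sigma=\mathbb G_m\times\prod_{Y\in\Sigma}\operatorname{GL}(H(Y)).$$
Then $G=\varprojlim A_\Sigma$, with surjective transition maps.

**Lemma 2.** *For each $\Sigma$ there is a subfield $k_1\subset\Omega$, finitely generated over $k_0$, and there are $k_1$-models of the members of $\Sigma$, such that $\Gamma_{k_1}$ acts through $A_\Sigma(\mathbb Q_\ell)$. The model of any $X_a\in\Sigma$ can be taken to be the given one.*

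Here the coordinate $c$ is the inverse cyclotomic character.

*Proof.* A *finite diagram* $D$ consists of finitely many members of $\mathcal V$, including those of $\Sigma$, together with finitely many morphisms between them and finitely many cycles on them. Imposing only the conditions attached to $D$ defines an algebraic group $G_D$, and $\mathcal O(G)=\varinjlim\mathcal O(G_D)$.

The ideal of $A_\Sigma$ in $\mathcal O(B_\Sigma)$ is thus the directed union of the kernels of $\mathcal O(B_\Sigma)\to\mathcal O(G_D)$. Since $\mathcal O(B_\Sigma)$ is noetherian, it equals one of these kernels. For that $D$, the map $G_D\to B_\Sigma$ factors through $A_\Sigma$.

Take for $k_1$ a finitely generated field of definition of $D$. The Galois action respects the products, pull-backs and cycle classes in $D$, so it factors through $G_D(\mathbb Q_\ell)$. ∎

**Lemma 3.** *For each $\Sigma$ there are an element $\varphi\in A_\Sigma^\circ(\mathbb Q_\ell)$ and a homomorphism $\nu:\overline{\mathbb Q}_\ell^\times\to\mathbb Q$ such that:*

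*(i) if $Y\in\Sigma$, every eigenvalue $\alpha$ of $\varphi$ on $H^i(Y)$ satisfies $0\le\nu(\alpha)\le i$;*

*(ii) if $X_a\in\Sigma$, the values of $\nu$ on the eigenvalues of $\varphi$ on $V_a$ are $(n\pm h_j)/2$, for $1\le j\le g$.*

*Proof.* Take $k_1$ as in Lemma 2. Spread the members of $\Sigma$ out to smooth projective schemes over a normal integral $k_0$-variety $T$ with function field $k_1$. Use the constant families for the $X_a$. The Galois action factors through the quotient $\pi_1(T)$ of $\Gamma_{k_1}$, so $\pi_1(T)$ maps into $A_\Sigma(\mathbb Q_\ell)$.

Choose a closed point of $T$. Its residue field $k'$ is finite over $k_0$. Choose a place of $k'$ above $v$, with residue field $\mathbb F_{q'}$. Let $\varphi$ be the image of a lift of geometric Frobenius at this place under
$$\Gamma_{k'}\to\pi_1(T)\to A_\Sigma(\mathbb Q_\ell).$$
Let $\nu$ be a $p$-adic valuation on $\overline{\mathbb Q}\subset\overline{\mathbb Q}_\ell$ with $\nu(q')=1$. Since $\mathbb Q$ is divisible, $\nu$ extends to a homomorphism on $\overline{\mathbb Q}_\ell^\times$.

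Smooth and proper base change and (F4) give (i). Proposition 1(i) gives (ii). Finally, choose $e\ge1$ with $\varphi^e\in A_\Sigma^\circ$, and replace $(\varphi,\nu)$ by $(\varphi^e,\nu/e)$. ∎

## 4. The cocharacter

We do not assume that $G$ is reductive. Let $\overline A_\Sigma$ be the quotient of $A_\Sigma^\circ$ by its unipotent radical. These connected reductive groups form an inverse system with surjective transition maps.

### 4.1 The symplectic factors

Suppose $X_a\in\Sigma$. The group $A_\Sigma$ respects the cup product $V_a\otimes V_a\to H^{2n}(X_a)$, so it acts on $V_a$ through $\operatorname{GSp}(V_a)$.

The image of $\Gamma_{k_1}$ in $\Gamma_{k_0}$ is open. Proposition 1(ii) and Lemma 2 therefore show that the image of $A_\Sigma^\circ$ in $\operatorname{GL}(V_a)$ contains $\operatorname{Sp}(V_a)$. In particular $V_a$ is irreducible, so the unipotent radical acts trivially on it. We obtain a surjection
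$$\overline A_\Sigma^{\,\rm der}\longrightarrow\operatorname{Sp}(V_a).$$

The source is the almost direct product of its almost simple normal subgroups. The surjection is trivial on all of them but one. On that one it is an isogeny, hence an isomorphism, because $\operatorname{Sp}(V_a)$ is simply connected. Its inverse is a homomorphism
$$s_{a,\Sigma}:\operatorname{Sp}(V_a)\longrightarrow\overline A_\Sigma$$
with normal image.

By the uniqueness of this factor, the $s_{a,\Sigma}$ are compatible with the transition maps. If $X_a\notin\Sigma$, define $s_{a,\Sigma}$ by projecting from $\overline A_{\Sigma\cup\{X_a\}}$.

**Lemma 4.** *For fixed $\Sigma$, the images of the $s_{a,\Sigma}$ commute pairwise, and all but finitely many are trivial.*

*Proof.* Let $b<a$. To prove commutation we may enlarge $\Sigma$ to contain $X_a$ and $X_b$.

Suppose the two factors coincide. Then the image of $\overline A_\Sigma^{\,\rm der}$ in $\operatorname{Sp}(V_b)\times\operatorname{Sp}(V_a)$ is the graph of an isomorphism. But this image contains the connected perfect group $1\times\operatorname{Sp}(V_a)$, by Proposition 1(ii) and Lemma 2. So the factors are distinct, and they commute.

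For any $\Sigma$, the nontrivial images are thus pairwise commuting almost simple normal subgroups. They are therefore distinct, and $\overline A_\Sigma$ has only finitely many such subgroups. ∎

Fix admissible sequences $m^{(a)}$. In a symplectic $K$-basis of $V_a$, let $\mu_a$ be the diagonal cocharacter of $\operatorname{Sp}(V_a)$ with weights $\pm m_1^{(a)},\dots,\pm m_g^{(a)}$. By Lemma 4,
$$\overline\mu_\Sigma(t)=\prod_a s_{a,\Sigma}(\mu_a(t))$$
defines a compatible system of cocharacters of the $\overline A_\Sigma$.

### 4.2 Lifting to $G$

**Lemma 5.** *There is a cocharacter $\mu:\mathbb G_m\to G$, defined over $K$, that induces every $\overline\mu_\Sigma$. It satisfies $c\circ\mu=1$.*

*Proof.* Put $G^\circ=\varprojlim A_\Sigma^\circ$, and let $U$ be the kernel of the quotient map $G^\circ\to\varprojlim\overline A_\Sigma$. We are given a cocharacter $\overline\mu$ of $G^\circ/U$.

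Consider pairs $(N,\mu_N)$, where $N\subset U$ is a closed normal subgroup of $G^\circ$ and $\mu_N:\mathbb G_m\to G^\circ/N$ lifts $\overline\mu$. Order them by further lifting. A chain has an upper bound, because $G^\circ/\bigcap N_i=\varprojlim G^\circ/N_i$. By Zorn's lemma there is a maximal pair.

Suppose $N\ne1$. Choose $\Sigma$ such that the image $N'$ of $N$ in $A_\Sigma^\circ$ is nontrivial, and let $N_\Sigma=\ker(G^\circ\to A_\Sigma^\circ)$. Then
$$G^\circ/(N\cap N_\Sigma)=(G^\circ/N)\times_{A_\Sigma^\circ/N'}A_\Sigma^\circ .$$
The group $N'$ is unipotent. In characteristic zero an extension of $\mathbb G_m$ by a unipotent algebraic group splits, by the Levi decomposition. So the cocharacter of $A_\Sigma^\circ/N'$ induced by $\mu_N$ lifts to $A_\Sigma^\circ$. This lifts $\mu_N$ to $G^\circ/(N\cap N_\Sigma)$, contradicting maximality. Hence $N=1$.

The character $c$ factors through $\overline A_\Sigma$ and is trivial on its derived group. Hence $c\circ\mu=1$. ∎

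## 5. The weight estimate

Write $H^i(Y)_w$ for the subspace on which $\mu(t)$ acts by $t^w$.

**Proposition 6.** *Let $Y$ be any smooth projective $\Omega$-scheme. If $H^i(Y)_w\ne0$ and $w\ne0$, then $2|w|<i$ and $i\ge n$.*

*Proof.* We may assume $Y\in\mathcal V$. By Lemma 4 we can choose $\Sigma$ containing $Y$ and every $X_a$ for which $s_{a,\{Y\}}$ is nontrivial. Let $I=\{a:X_a\in\Sigma\}$. Extend scalars to $\overline{\mathbb Q}_\ell$.

The weight $w$ occurs in some irreducible subquotient $W$ of the $A_\Sigma^\circ$-module $H^i(Y)$. The action on $W$ factors through $\overline A_{\{Y\}}$. Thus $\mu$ acts on $W$ through $\prod_{a\in I}s_{a,\Sigma}\circ\mu_a$.

Let $S=\prod_{a\in I}\operatorname{Sp}(V_a)$. Its image in the connected reductive group $\overline A_\Sigma$ is normal. Hence $\overline A_\Sigma$ is the product of this image and its centraliser $C$. It follows that $W$ is isotypic as a representation of $S$. Write its irreducible type as
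$$E=\bigotimes_{a\in I}E(\lambda^{(a)}),$$
with highest weights $\lambda^{(a)}=(\lambda_1^{(a)}\ge\dots\ge\lambda_g^{(a)}\ge0)$. Since $w\ne0$, some $\lambda^{(a)}$ is nonzero.

**Step 1: a bound for $w$.** Each $m^{(a)}$ is dominant, and the lowest weight of $E(\lambda^{(a)})$ is $-\lambda^{(a)}$. Therefore
$$|w|\le\sum_{a\in I}\sum_{j=1}^g\lambda_j^{(a)}m_j^{(a)}.\tag{2}$$

**Step 2: a bound for the highest weights.** Take $(\varphi,\nu)$ from Lemma 3. Write the image of $\varphi$ in $\overline A_\Sigma$ as $\sigma\gamma$, where $\sigma$ is the image of $(\sigma_a)\in S$ and $\gamma\in C$.

Label the eigenvalues of $\sigma_a$ on $V_a$ as $\tau_{a,j}^{\pm1}$, with
$$\nu(\tau_{a,1})\ge\dots\ge\nu(\tau_{a,g})\ge0.$$
By Schur's lemma, $\gamma$ is a scalar on $V_a$. By Lemma 3(ii), the multiset $\{\pm\nu(\tau_{a,j})\}_j$ is then a translate of $\{\pm h_j/2\}_j$. Both have sum zero, so
$$\nu(\tau_{a,j})=h_j/2.$$

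Let $\beta$ be an eigenvalue of $\gamma$ on $W$. Its eigenspace is $S$-stable, so it contains a copy of $E$. The highest and lowest weights of $E$ show that both
$$\beta\prod_{a,j}\tau_{a,j}^{\lambda_j^{(a)}}\qquad\text{and}\qquad\beta\prod_{a,j}\tau_{a,j}^{-\lambda_j^{(a)}}$$
are eigenvalues of $\varphi$ on $H^i(Y)$. By Lemma 3(i), their values under $\nu$ differ by at most $i$. That is,
$$\sum_{a\in I}\sum_{j=1}^g\lambda_j^{(a)}h_j\le i.\tag{3}$$
Some $\lambda_1^{(a)}$ is at least $1$, so $i\ge h_1=n$.

**Step 3: comparison.** Let $\lambda$ be dominant and $m$ admissible, and put $\lambda_{g+1}=0$. Summation by parts and (1) give
$$\sum_{j=1}^g\lambda_j(h_j-2m_j)=\sum_{r=1}^g(\lambda_r-\lambda_{r+1})\sum_{j\le r}(h_j-2m_j)\ \ge\ \lambda_1.$$
Combining this with (2) and (3) yields
$$i-2|w|\ \ge\ \sum_{a\in I}\lambda_1^{(a)}\ >\ 0.\qquad∎$$

## 6. Proofs of Theorem A and Corollary B

### 6.1 Proof of Theorem A

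Define
$$\widetilde H^u(Y)=\bigoplus_{i+2w=u}H^i(Y)_w .$$
Keep the products, pull-backs and cycle classes of $H$. Keep also its trace, regarded as a linear form on all of $H(Y)$ that vanishes outside the top degree.

The cocharacter $\mu$ acts by algebra automorphisms commuting with pull-backs. So $\widetilde H$ is a functor to graded algebras. Degrees change by even integers, so graded commutativity and all sign conventions are unaffected.

Since $c\circ\mu=1$, cycle classes have weight zero, and $\operatorname{cl}$ maps $CH^r(Y)$ into $\widetilde H^{2r}(Y)$.

Let $Y$ have pure dimension $e$. The space $H^{2e}(Y)$ is spanned by classes of points, so it has weight zero. Hence the trace vanishes on $\widetilde H^u(Y)$ for $u\ne2e$. The pairing $\operatorname{Tr}(xy)$ on $H(Y)$ is perfect and is homogeneous for the new grading. This proves (W2).

The Künneth map $x\otimes y\mapsto p_1^*x\cdot p_2^*y$ is bijective and preserves the new grading. This proves (W3), since the traces are unchanged.

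Push-forwards are the adjoints of pull-backs, so they too are unchanged. The identities in (W4) are therefore those of $H$.

It remains to prove (W1). By Proposition 6, $H^0(Y)$ has weight zero, and for $i>0$ the space $H^i(Y)$ lies in strictly positive new degrees. Thus
$$\widetilde H^u(Y)=0\quad(u<0),\qquad \widetilde H^0(Y)=H^0(Y).$$
Vanishing for $u>2e$ follows from (W2). So $\widetilde H$ is a Weil cohomology, and (a) holds.

For (b), $H(X_a)$ is the sum of $V_a$ and the span of the powers of the hyperplane class. The cocharacter $\mu$ acts on $V_a$ by $\mu_a$ and fixes those powers.

For (c), Proposition 6 shows that $H^i(Y)$ has weight zero for $i<n$. If $\dim Y<n$, duality gives the same conclusion in all degrees. The cohomology of an abelian variety is generated by $H^1$, so it also has weight zero. ∎

### 6.2 Proof of Corollary B

Write $V=V_a$ and $m=m^{(a)}$, and let $L$ be the hyperplane class. Put $u=n-2m_1$. Then $u$ is odd, $1\le u\le n-2$, and
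$$0\ne\widetilde H^u(X)\subsetneq V.$$

**(1)** The classical group $H^u(X)$ is zero.

**(2)** Since $k$ is infinite, $X$ has a smooth hyperplane section $Z$ over $k$. It is a hypersurface of even dimension, so it has no odd cohomology. The restriction $\widetilde H^u(X)\to\widetilde H^u(Z)=0$ is not injective, contrary to weak Lefschetz.

Next, $L\cdot V\subset H^{n+2}(X)=0$. So $L^{n-u}:\widetilde H^u(X)\to\widetilde H^{2n-u}(X)$ is zero, contrary to hard Lefschetz.

**(3)** Let $\operatorname{Sp}(V)$ act on $H(X)$ by its standard action on $V$, fixing the powers of $L$. This is the action of the derived group of $A_{\{X\}}^\circ$, on which $c=1$. Consequently all cycle classes in $H(X^r)=H(X)^{\otimes r}$ are $\operatorname{Sp}(V)$-invariant.

Algebraic self-correspondences of $X$, and their $K$-linear combinations, therefore commute with $\operatorname{Sp}(V)$. They act on $V$ by scalars. The projector onto $\widetilde H^u(X)$ does not, so it is not algebraic.

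For conjecture D, consider the algebraic class
$$\delta=[\Delta_X]-\frac1d\sum_{j=0}^nL^j\otimes L^{n-j}\in V\otimes V.$$
It spans the invariants of $V\otimes V$. By the first fundamental theorem of invariant theory for $\operatorname{Sp}$, the invariants of $H(X)^{\otimes r}$ are spanned by products of pull-backs of $L$ and $\delta$. They are thus spanned by classes of cycles defined over $k$.

Since $\operatorname{Sp}(V)$ is reductive, the Poincaré pairing remains perfect on the invariants. The class of a numerically trivial cycle is invariant and orthogonal to all invariants, so it is zero. Thus D holds on $X^r$ for $H$, and by Theorem A(a) also for $\widetilde H$. ∎

## 7. Proof of Theorem C

**Construction.** The Weil cohomology $\widetilde H$ defines a symmetric monoidal functor from Chow motives over $\Omega$ to graded vector spaces [An, 4.2.5.1].

Bondarko's weight complex is an exact functor from $DM_{\rm gm}(\Omega,\mathbb Q)$ to bounded complexes of Chow motives, and it is the identity on Chow motives. It is a symmetric monoidal functor of $\infty$-categories [Ao, Corollary 4.5]. Apply $\widetilde H$ termwise and take total complexes. This gives an exact symmetric monoidal functor
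$$R:DM_{\rm gm}(\Omega,\mathbb Q)^{\rm op}\longrightarrow D^b(K).$$
Put $\widetilde H^i(U)=H^iR(M(U))$. For smooth projective $U$ this agrees with the earlier definition. As before, compose with base change from $k$.

**The axioms of [CD1].** The diagonals make $U\mapsto R(M(U))$ a presheaf of $E_\infty$-algebras over $K$. Since $\operatorname{char}K=0$, it is represented by a presheaf of commutative differential graded algebras. The dimension, homotopy, stability, excision and Künneth axioms follow from Nisnevich excision for motives and the identities
$$M(\mathrm{pt})=M(\mathbb A^1)=\mathbb Q,\qquad M(\mathbb G_m)=\mathbb Q\oplus\mathbb Q(1)[1],\qquad M(U\times U')=M(U)\otimes M(U').$$

**The axioms of [BV].** We index so that $\mathbb Q(1)[2]$ lies in degree $2$. Two further properties must be checked:

* a smooth $e$-fold has cohomology only in degrees $[0,2e]$;
* a connected $\Omega$-variety has $\widetilde H^0=K$.

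First let $U$ be the complement of a strict normal crossings divisor in a smooth projective variety. Remove the boundary components one at a time. Each step has the form $U=U'\setminus D$ with $D$ a smooth divisor, and gives a Gysin sequence
$$\widetilde H^{i-2}(D)\to\widetilde H^i(U')\to\widetilde H^i(U)\to\widetilde H^{i-1}(D).\tag{4}$$
Both properties follow from (W1) by induction on the number of boundary components.

A general smooth connected $U$ has a projective alteration $U'\to U$ with $U'$ of the preceding kind [dJ]. With rational coefficients, $M(U)$ is a direct summand of $M(U')$. Both properties follow for $U$.

For a singular connected $Z$, take a proper hypercover $Z_\bullet$ by smooth schemes. By $h$-descent with rational coefficients [CD2], $M(Z)$ is the colimit of the $M(Z_j)$. Extend $R$ to ind-objects, so that it sends colimits to limits. The resulting first-quadrant spectral sequence gives
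$$\widetilde H^0(Z)=\ker\bigl(\widetilde H^0(Z_0)\to\widetilde H^0(Z_1)\bigr)=K.$$

**Failure of affine vanishing.** Let $X$ and $Z$ be as in §6.2. Since $Z$ has no odd cohomology, (4) embeds the nonzero space $\widetilde H^{n+2m_1}(X)$ in $\widetilde H^{n+2m_1}(X\setminus Z)$. The variety $X\setminus Z$ is smooth and affine of dimension $n$.

**The universal categories.** By [BV], each mixed Weil cohomology is the push-forward of the universal one, $MW$, along an exact tensor functor $\Psi$ on $\mathcal{MW}$. Two theories are *equivalent* when their functors have the same kernel.

For a set $J$ of positive integers, take $m^{(a)}=((n-1)/2,0,\dots,0)$ if $a\in J$, and $m^{(a)}=0$ otherwise. The corresponding functor $\Psi_J$ kills $MW^1(X_a)$ exactly when $a\notin J$. Distinct sets $J$ therefore give inequivalent theories.

In particular, $\Psi_\varnothing$ kills the nonzero object $MW^1(X_1)$. If $\mathcal{MW}$ were connected, meaning that $\operatorname{End}(\mathbb 1)$ is a field, then $\Psi_\varnothing$ would be faithful [DM, Proposition 1.19]. So $\mathcal{MW}$ is not connected. The same argument applies to $\mathcal W_{\rm ab}$. ∎

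## 8. Conditional optimality

Nothing above depends on this section. Here $H'$ denotes an arbitrary Weil cohomology.

**Proposition 7.**

*(a) Assume, over finite fields, Tate's conjecture on the poles of zeta functions and Beilinson's conjecture that rational and numerical equivalence agree with rational coefficients. If the base field is algebraic over $\mathbb F_p$, then $H'$ has the classical Betti numbers.*

*(b) Over an algebraically closed field, a smooth projective surface whose motive is finite-dimensional in the sense of [Ki] has the classical Betti numbers for $H'$.*

*(c) Assume that Chow motives over $\mathbb C$ are finite-dimensional, and that a Chow motive with effective Hodge structure is effective. Then, for every $H'$ over $\mathbb C$, the Poincaré polynomial of every smooth hypersurface $X$ of degree $d$ in $\mathbb P^{n+1}$ has the form in Theorem A(b), with $m$ admissible.*

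The effectivity assumption in (c) is the motivic form of the generalised Hodge conjecture.

*Proof.* (a) Restricting $H'$ along base change, we may assume that the base field is $\mathbb F_q$. We may also assume that the coefficient field contains $\overline{\mathbb Q}$.

Under the hypotheses, every Chow motive with $\overline{\mathbb Q}$-coefficients is a sum of invertible motives, and these are classified by the group of Weil $q$-numbers [Mi, §2]. The functor $H'$ sends the motive attached to $\alpha$ to a line in some degree $\epsilon(\alpha)$. The map $\epsilon$ is a homomorphism to $\mathbb Z$, and $\epsilon(q)=2$.

The Weil numbers of weight zero form a divisible group, so $\epsilon$ vanishes on them. If $\alpha$ has weight $i$, then $\alpha^2q^{-i}$ has weight zero. Hence $\epsilon(\alpha)=i$, independently of $H'$.

(b) Use Murre's decomposition $\mathfrak h=\bigoplus_{i=0}^4\mathfrak h^i$ [Mu]. The motive $\mathfrak h^1$ is a summand of $\mathfrak h^1$ of a curve, and $\mathfrak h^3\cong\mathfrak h^1(-1)$. Thus $H'(\mathfrak h^i)$ lies in degree $i$ for $i\ne2$.

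Finite-dimensionality and the classical realisation show that an exterior power of $\mathfrak h^2$ vanishes. Hence $H'(\mathfrak h^2)$ lies in even degrees. Degrees $0$ and $4$ are exhausted by $\mathfrak h^0$ and $\mathfrak h^4$, so it lies in degree $2$. Each Betti number is therefore, up to sign, the categorical dimension of $\mathfrak h^i$, which does not depend on $H'$.

(c) Let $M$ be the complement of the Tate summands in $\mathfrak h(X)$. By finite-dimensionality, a symmetric power of $M$ vanishes. So $H'(M)$ lies in odd degrees, and its total dimension is $2g$. By Poincaré duality its degrees are $n\pm2m_j$ for some integers $m_1\ge\dots\ge m_g\ge0$.

For $1\le r\le g$, put
$$c_r=\sum_{j\le r}\frac{n-h_j}{2},\qquad N_r=(\operatorname{Sym}^rM)(c_r).$$
The Hodge structure of $N_r$ is $(\bigwedge^rH^n(X))(c_r)$. It is effective, of weight $\sum_{j\le r}h_j>0$. By assumption, $N_r$ is a summand of some $\mathfrak h(Y)$.

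A projector acts on $H'^0(Y)$ through its action on $CH^0(Y)_{\mathbb Q}$, so its rank there is the same for all Weil cohomologies. For $N_r$ this rank is zero, as singular cohomology shows. Thus $H'(N_r)$ lies in strictly positive degrees.

The product of $r$ basis vectors of $H'(M)$ of lowest degrees is a nonzero element of $H'(N_r)$. Its degree is
$$\sum_{j\le r}(n-2m_j)-2c_r=\sum_{j\le r}(h_j-2m_j).$$
This number is therefore positive, which is (1). ∎

## References

[An] Y. André, *Une introduction aux motifs*, Panoramas et Synthèses 17, SMF, 2004.

[Ao] K. Aoki, The weight complex functor is symmetric monoidal, *Adv. Math.* 368 (2020); arXiv:1904.01384.

[BV] L. Barbieri-Viale, *Mixed motives*, arXiv preprint, January 2025.

[BVK] L. Barbieri-Viale and B. Kahn, *Universal Weil cohomology*, arXiv:2401.14127.

[CD1] D.-C. Cisinski and F. Déglise, Mixed Weil cohomologies, *Adv. Math.* 230 (2012); arXiv:0712.3291.

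[CD2] D.-C. Cisinski and F. Déglise, *Triangulated Categories of Mixed Motives*, Springer, 2019.

[De] P. Deligne, La conjecture de Weil II, *Publ. Math. IHÉS* 52 (1980).

[dJ] A. J. de Jong, Smoothness, semi-stability and alterations, *Publ. Math. IHÉS* 83 (1996).

[DM] P. Deligne and J. S. Milne, Tannakian categories, in Lecture Notes in Math. 900, Springer, 1982.

[Es] H. Esnault, Deligne's integrality theorem in unequal characteristic and rational points over finite fields, with an appendix by P. Deligne and H. Esnault, *Ann. of Math.* 164 (2006); arXiv:math/0405318.

[Il] L. Illusie, Ordinarité des intersections complètes générales, in *The Grothendieck Festschrift II*, Birkhäuser, 1990.

[Ki] S.-I. Kimura, Chow groups are finite dimensional, in some sense, *Math. Ann.* 331 (2005).

[Kl] S. Kleiman, Algebraic cycles and the Weil conjectures, in *Dix exposés sur la cohomologie des schémas*, North-Holland, 1968.

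[KM] N. Katz and W. Messing, Some consequences of the Riemann hypothesis for varieties over finite fields, *Invent. Math.* 23 (1974).

[KS] N. Katz and P. Sarnak, *Random Matrices, Frobenius Eigenvalues, and Monodromy*, AMS, 1999.

[Mi] J. S. Milne, Motives over finite fields, in *Motives*, Proc. Sympos. Pure Math. 55, Part 1, AMS, 1994.

[Mu] J. P. Murre, On the motive of an algebraic surface, *J. reine angew. Math.* 409 (1990).

[Pe] C. Peters, *Incidence equivalence, a survey*, arXiv:2607.22233.

[Se] J.-P. Serre, *Lectures on the Mordell–Weil Theorem*, Vieweg, 1989.

[St] The Stacks Project, chapter *Weil Cohomology Theories*, Tag 0FFG, especially the section "Weil cohomology theories, II".

[We] A. Weil, Numbers of solutions of equations in finite fields, *Bull. Amer. Math. Soc.* 55 (1949).
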